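\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\Sp}{{\mathbb S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon_0}
\newcommand{\vol}{\,d\mathrm{vol}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The threshold for the multiplier corona theorem]{The Drury--Arveson space is the threshold for the multiplier corona theorem}
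\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_s$, $s>0$, be the space on the unit ball of $\CC^n$ with reproducing kernel $(1-\ip{x,y})^{-s}$. Using commutant lifting, Costea, Sawyer and Wick proved the corona theorem for its multiplier algebra when $s\le 1$, that is, up to the Drury--Arveson space. They left the range $s>1$ open. We settle it for $n\ge4$: the corona theorem holds if and only if $s\le1$.

In fact, we construct one pair of functions which are multipliers of $\cH_s$ for every $s>1$, are jointly bounded below, and admit no bounded solution of the B\'ezout equation. The pair oscillates only near a sparse family of branching curves, and the obstruction comes from a maximum principle on thin tubes inside one of its fibers.

We deduce that the Toeplitz corona theorem fails for every $s>1$. We also show that the corona theorem fails for every power $s>1$ of the kernel of any of Popescu's regular domains in at least four variables.
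\end{abstract}

\maketitle

\section*{Introduction}

The commutant lifting theorem of Sarason \cite{S} and Sz.-Nagy--Foia\c s \cite{SzF}, a close relative of And\^o's dilation theorem \cite{An}, implies that the B\'ezout equation
$$
F\cdot g:=F^{(1)}g^{(1)}+\cdots+F^{(m)}g^{(m)}=1
$$
can be solved in $H^\infty(\DD)$ as soon as the row operator $M_F$ is surjective on the Hardy space. By Carleson's corona theorem \cite{Ca}, this happens whenever $\inf|F|>0$. Commutant lifting extends to complete Pick spaces \cite{BTV} and to Popescu's noncommutative regular domains \cite{Po1}. Our point of departure is the intertwining dilation theorem of \cite{Po2}, which constructs the lifting explicitly and yields And\^o type inequalities on bi-domains.

Let $f=\sum a_\alpha Z_\alpha$ be a positive regular polynomial in $n$ indeterminates: $a_\alpha\geq0$, there is no constant term, and all linear coefficients are positive. The commutative model attached to $f$ in \cite{Po1}, \cite{Po2} is the Hilbert space with kernel
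$$
\kappa_f(x,y):=\frac1{1-\sum a_\alpha x_\alpha\overline{y_\alpha}}
\qquad\text{on}\qquad
\cD_f^\circ:=\Big\{x\in\CC^n:\ \sum a_\alpha|x_\alpha|^2<1\Big\}.
$$
The lifting theory does not cover the powers $\kappa_f^s$ with $s>1$, although they arise at once: $\kappa_f^2$ is the restriction to the diagonal of the product kernel of the bi-domain $\cD_f^\circ\times\cD_f^\circ$. We ask whether the corona theorem survives there.

The basic case is the unit ball $\BB_n$. Write $\cH_s$ for the space with kernel $(1-\ip{x,y})^{-s}$ and $\cM_s$ for its multiplier algebra. Thus $\cH_1$ is the Drury--Arveson space, $\cH_s$ is the Besov--Sobolev space $B_2^{s/2}$, and $\cM_s=H^\infty(\BB_n)$ for $s\ge n$. We say that $\cM_s$ {\it satisfies the corona theorem} if every finite tuple $F$ in $\cM_s$ with $\inf|F|>0$ has a B\'ezout solution in $\cM_s$. Equivalently, $\BB_n$ is dense in the maximal ideal space of $\cM_s$.

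Following work of Varopoulos \cite{Va}, Andersson--Carlsson \cite{AC} and Ortega--F\`abrega \cite{OF}, Costea, Sawyer and Wick \cite{CSW} proved that $M_F$ is surjective on $\cH_s$ for all such $F$ and all $s$. For $s\le1$, commutant lifting then gave them the corona theorem. They list as open the range $1<s<n$, together with the classical case of $H^\infty(\BB_n)$. The counterexamples of Sibony \cite{Si}, Forn\ae ss--Sibony \cite{FS} and, recently, \cite{Xu} concern domains with weakly pseudoconvex boundary points.

Our main result (Theorem \ref{main}) is that, for $n\ge4$, there is a pair
$$
F=(F^{(1)},F^{(2)}),\qquad F^{(1)},F^{(2)}\in\bigcap_{s>1}\cM_s,\qquad \inf_{\BB_n}|F|>0,
$$
for which $F\cdot g=1$ has no bounded holomorphic solution. Hence
$$
\cM_s\ \text{ satisfies the corona theorem}\quad\Longleftrightarrow\quad s\le1 .
$$
The heart of the matter is the range of $s$ just above $1$. A bounded function of $m$ of the variables is automatically a multiplier of $\cH_s$ only when $s\ge m$. So for $1<s<2$ nothing can be imported from $H^\infty$ of a smaller ball, since the only one available is the disc. The data have to be nearly constant away from a set hardly larger than a circle. At the other end of the scale, the theorem includes $H^\infty(\BB_n)$, $n\geq 4$, and is thus incompatible with the affirmative answer announced in \cite{Pa}. We do not decide the cases $n=2,3$.

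In Section 2, we prove a rigidity theorem. Suppose a fiber of $F$ contains a uniformly pseudoconcave subset, however thin. Then every bounded function becomes locally a function of $F$ in some limit under automorphisms. For suitable $F$, Hartogs' theorem forbids this for a B\'ezout solution. Limits under automorphisms go back to Hoffman \cite{Ho}, and sets with a local maximum property were studied by S\l odkowski \cite{Sl}. Forced analytic continuation as a source of coronas appears in \cite{Si} and in the work of L\'arusson \cite{La}.

In Section 3, we build $F$ by adding, at smaller and smaller scales, oscillating terms supported near curves $\gamma_0,\gamma_1,\ldots$ in the sphere. Superpositions of localized oscillations are familiar from the construction of inner functions \cite{Al}, \cite{Lo}. Each curve arises from the previous one by extracting a square root, a device borrowed from Wermer's example of a hull without analytic structure \cite{We}.

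In Section 4, we show that this branching produces the required pseudoconcave set. In Section 5, we prove the multiplier estimates and the main theorem. We then apply it to commutant lifting and extend it to the kernels $\kappa_f^s$.

\section{Preliminaries on weighted spaces and curves in the sphere}

This section collects what we need about $\cH_s$ and describes the curves that carry the construction.

By the Schur product theorem, $\cM_s\subseteq\cM_{s'}$ contractively when $s\le s'$. Combine this with the expansion
$$
(1-\ip{x',y'}-\ip{x'',y''})^{-s}=\sum_{l\ge0}\binom{s+l-1}{l}\ip{x'',y''}^l(1-\ip{x',y'})^{-s-l}.
$$
It follows that a scalar or operator valued multiplier of $\cH_s(\BB_m)$ is a multiplier of $\cH_s(\BB_n)$, $n>m$, with the same norm. Composition with an automorphism of the ball preserves multiplier norms. The next result is used only to draw consequences from our example.

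\begin{theorem}[\cite{CSW}]\label{csw}
Let $s>0$ and let $F$ be a finite tuple in $\cM_s$ with $\inf|F|>0$. Then the row operator $M_F$ maps onto $\cH_s$. If $s\le1$, then $F\cdot g=1$ has a solution in $\cM_s$.
\end{theorem}

Until Theorem \ref{main} we take $n=4$ and write $\BB:=\BB_4$, $\Sp:=\partial\BB$. Put
$$
h(x):=1-|x|^2,\qquad d(x,y):=|1-\ip{x,y}|^{1/2},
$$
and let $\sR$ be the radial derivative. Testing on homogeneous polynomials gives, for each integer $a\geq1$ with $2a+s>4$,
\begin{equation}\label{norm}
\|g\|_{\cH_s}^2\asymp|g(0)|^2+\int_\BB|h^a\sR^ag|^2h^{s-5}\vol .
\end{equation}
On $\overline\BB$, the function $d$ satisfies the triangle inequality and $h(x)\le2d(x,y)^2$. The set $B(x,R):=\{y\in\overline\BB:d(x,y)\le R\}$ has volume $O(R^{10})$. Its intersection with $\Sp$ is covered by $O((R/r)^8)$ such sets of radius $r\le R$. See \cite[Chapter 5]{Ru}.

For $0<r\le1$ let $\BB^r:=(1+r^2)\BB$. Dividing $x\in\BB^r$ by $1+r^2$ changes $d(x,y)$, $y\in\overline\BB$, by at most $r$. So the triangle inequality remains true, up to an additive error $2r$, when one of the points is in $\BB^r$.

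Given $\xi\in\Sp$ and a unitary $U:\CC^3\to\xi^\perp$, the {\it chart at $\xi$ of scale $r$} is
$$
\Phi(z,w)=\Phi_{\xi,r}(z,w):=(1+ir^2w)\xi+rUz,\qquad z\in\CC^3,\ w\in\CC .
$$
Note that $\Phi_{\xi,r/L}(z,w)=\Phi_{\xi,r}(z/L,w/L^2)$. We have
\begin{align}
r^{-2}h(\Phi(z,w))&=2\im w-|z|^2-r^2|w|^2,\label{height}\\
ir^{-2}\big(1-\ip{\Phi(z,w),\Phi(z',w')}\big)&=w-\overline{w'}-i\ip{z,z'}-ir^2w\overline{w'}.\label{kernel}
\end{align}
In particular, $d(\Phi(z,w),\xi)^2=r^2|w|$. The chart maps $\{|z|,|w|\le1/2\}$ into $\BB^r$, and $\Phi(z,w)\in\BB^r$ implies $|z|^2<2\im w+3$. The vector $d\Phi(\dot z,\dot w)$ is orthogonal to $\Phi(z,w)$ exactly when
\begin{equation}\label{horiz}
\dot w=i\ip{\dot z,z}/(1-ir^2\overline w).
\end{equation}
For $|z|,|w|\leq 1/2$ its length is then $r|\dot z|(1+O(r^2|z|^2))$.

We call a pair $(V,\gamma)$ {\it $K$-regular at scale $r$} if the following three conditions hold.
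\begin{enumerate}
\item[(R1)] $V:\CC^4\to\CC^3$ is entire and $|V|\le K$ on $\BB^r$.
\item[(R2)] $\gamma$ is a nonempty, open and closed subset of $\Sp\cap V^{-1}(0)$.
\item[(R3)] For $\xi\in\gamma$, the map $A(\xi):=r\,dV(\xi)|_{\xi^\perp}$ is invertible and $\|A(\xi)^{-1}\|\le K$.
\end{enumerate}
Let $G(\xi)$ be the upper triangular matrix with positive diagonal such that $G^*G=(AA^*)^{-1}$. Then $G(\xi)A(\xi)$ is unitary. A chart at $\xi$, of any scale, is {\it adapted} if $U=(G(\xi)A(\xi))^{-1}$.

\begin{lemma}\label{curve}
Let $(V,\gamma)$ be $K$-regular at scale $r$. Then $\gamma$ is a finite union of disjoint smooth closed curves, which can be parametrized so that $\ip{\gamma'(\tau),\gamma(\tau)}=i$. Let $\ell$ be the measure $d\tau$, let $\xi=\gamma(\tau_0)$, and let $\Phi=\Phi_{\xi,r}$. The following hold with constants depending only on $K$.
\begin{enumerate}
\item[(i)] For $|z|,|w|\le1/4$,
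$$V\circ\Phi=A(\xi)Uz+O(|z|^2+|w|),\qquad \partial_z(V\circ\Phi)=A(\xi)U+O(|z|+|w|).$$
Near $0$, the zero set of $V\circ\Phi$ is a holomorphic graph $z=\zeta(w)=O(|w|)$.
\item[(ii)] For $|u|\le c$ we have $\gamma(\tau_0+r^2u)=\Phi(z(u),w(u))$, where $z(u)=O(|u|)$ and $w(u)=u+O(u^2)$. This arc is embedded and contains $\gamma\cap B(\xi,c'r)$. Hence $\ell(\gamma\cap B(\xi,R))\asymp R^2$ for $R\le r$.
\item[(iii)] $G$ and $G^{-1}$ are bounded, and $G(\gamma(\tau_0+r^2u))=G(\xi)+O(|u|)$ for $|u|\leq c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from the Cauchy estimates and the implicit function theorem.

The graph meets $\Sp$ where $2\im w=|\zeta(w)|^2+r^2|w|^2$. Near $0$ this is a single arc tangent to the real axis, and it lies in $\gamma$ by (R2). Points of $\Sp\cap B(\xi,c'r)$ have $|w|\le c'^2$ and $|z|^2\le2c'^2$, so the arc contains $\gamma\cap B(\xi,c'r)$. Along the arc, the normalization of the parameter reads
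$$w'(u)\big(1-ir^2\overline w-i\ip{\zeta'(w),\zeta(w)}\big)=1 .$$
This gives (ii).

By \eqref{horiz} and (i), the matrix $AA^*$ changes by $O(|u|)$ along the arc. Since $G$ is a smooth function of $AA^*$, (iii) follows.
\end{proof}

\section{Rigidity of bounded functions along thin subsets of a fiber}

Here we isolate the mechanism that excludes bounded solutions. For holomorphic maps $F,g:\BB\to\CC^2$, we say that $g$ {\it depends on} $F$ if
$$dg^{(i)}\wedge dF^{(1)}\wedge dF^{(2)}=0,\qquad i=1,2.$$
In that case $g$ is a holomorphic function of $F$ near each point where $F$ is a submersion. For $l=1,2$, put
$$
W_l:=\{v\in\CC^2:\ |v_1|<2,\ |v_2|<2,\ |v_l|>1/2\}.
$$

\begin{lemma}\label{hartogs}
Suppose that $\sigma_l:W_l\to\BB$, $l=1,2$, are holomorphic, that $\sigma_1(1,1)=\sigma_2(1,1)$, and that $|F(\sigma_l(v))-v|\le1/100$ on $W_l$. Then no solution of $F\cdot g=1$ depends on $F$.
\end{lemma}

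\begin{proof}
Let $W_l':=\{|v_1|,|v_2|<3/2,\ |v_l|>2/3\}$. Each $v\in W_l'$ is the center of a ball of radius $1/6$ in $W_l$. By the Cauchy estimates and the contraction principle, the equation $F(\sigma_l(v'))=v$ has a unique solution $v'$ within $1/12$ of $v$, and $v'$ is holomorphic in $v$. We obtain sections $\sigma_l':W_l'\to\BB$ of $F$. Both take the value $x_*:=\sigma_1(1,1)$ at $F(x_*)$, and $F$ is a submersion at $x_*$.

Suppose $g$ is a solution that depends on $F$. Then $g\circ\sigma_1'=g\circ\sigma_2'$ near $F(x_*)$, hence on the product of annuli $W_1'\cap W_2'$. The Laurent series of this common function has no negative powers of $v_2$, since it extends to $W_1'$. Likewise it has no negative powers of $v_1$. So it is a power series $g_0$ with $v\cdot g_0(v)=1$, which is absurd at $v=0$.
\end{proof}

\begin{theorem}\label{rigid}
Let $F,g:\BB\to\CC^2$ be bounded and holomorphic. Let $p\in\CC^2$, and let $S\subset F^{-1}(p)$ have points arbitrarily close to $\Sp$. Assume there is $\delta\in(0,1)$ such that the following hold for every automorphism $\varphi$ of $\BB$ with $\varphi(0)\in S$ close enough to $\Sp$.
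\begin{enumerate}
\item[(a)] Both singular values of $d(F\circ\varphi)(0)$ are at least $\delta$.
\item[(b)] There is a holomorphic function $q$ on $\{|\zeta|<\delta\}$, with $|q|\le1/\delta$ and $|q(0)|\le1$, such that
$$
|\zeta|<\delta,\quad F(\varphi(\zeta))=p,\quad |q(\zeta)|<1+\delta|\zeta|^2\quad\Longrightarrow\quad\varphi(\zeta)\in S .
$$
\end{enumerate}
Then there are automorphisms $\varphi_k$, with $\varphi_k(0)\in S$ and $|\varphi_k(0)|\to1$, such that $(F\circ\varphi_k,g\circ\varphi_k)$ converges locally uniformly to a pair $(\widehat F,\widehat g)$ in which $\widehat g$ depends on $\widehat F$.
\end{theorem}

\begin{proof}
We may assume $p=0$. Let $\cK$ be the set of all limits $\mathbf m=(\widehat F,\widehat g)$ along sequences with $\varphi_k(0)\in S$ and $|\varphi_k(0)|\to1$. It is nonempty and compact. By (a), each $\widehat F$ is a submersion at $0$. Thus its zero set near $0$ is a connected smooth surface $X_{\mathbf m}$, which we shrink as needed.

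Passing to a subsequence, the functions in (b) converge to some $\widehat q$. Put
$$
\Omega_{\mathbf m}:=\{\zeta\in X_{\mathbf m}:\ |\widehat q(\zeta)|<1+\delta|\zeta|^2\}.
$$
Each $\zeta\in\Omega_{\mathbf m}$ is a limit of zeros $\zeta_k$ of $F\circ\varphi_k$, and $\varphi_k(\zeta_k)\in S$ for large $k$ by (b). Therefore
\begin{equation}\label{sat}
\mathbf m\circ\varphi\in\cK\qquad\text{whenever }\varphi\text{ is an automorphism with }\varphi(0)\in\Omega_{\mathbf m}.
\end{equation}

Let $I$ be the ideal generated by the components of $\widehat F$. We construct polynomials $\Pi_k:\CC^2\to\CC^2$, $k\ge-1$, such that the sets
$$
\cK_k:=\{\mathbf m\in\cK:\ \widehat g-\Pi_k(\widehat F)\in I^{k+1}\text{ near }0\}
$$
are nonempty, compact and decreasing. Start with $\Pi_{-1}=0$, and suppose that $\Pi_{k-1}$ has been found. For $\mathbf m\in\cK_{k-1}$, write
$$
\widehat g-\Pi_{k-1}(\widehat F)=\sum_{|\alpha|=k}b_\alpha\widehat F^\alpha\quad\text{near }0 .
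$$
The restriction $b^{\mathbf m}$ of the vector $(b_\alpha)$ to $X_{\mathbf m}$ is holomorphic and uniquely determined.

Complete $\widehat F$ to a coordinate system at $0$ by two linear functions. The same linear functions work for all nearby members of $\cK$. In these coordinates, membership in $\cK_{k-1}$ is a condition on Taylor coefficients, and $b^{\mathbf m}(0)$ is a vector of Taylor coefficients. So sets of this form are closed, and $\mathbf m\mapsto b^{\mathbf m}(0)$ is continuous on $\cK_{k-1}$. Let $b^*$ be a value of this map of largest Euclidean norm. By \eqref{sat},
$$
|b^{\mathbf m}|\le|b^*|\quad\text{on }\Omega_{\mathbf m},\qquad \mathbf m\in\cK_{k-1}.
$$

Take $\mathbf m\in\cK_{k-1}$ with $b^{\mathbf m}(0)=b^*$. Since $X_{\mathbf m}$ is a surface, the set $\{\zeta\in X_{\mathbf m}:\widehat q(\zeta)=\widehat q(0)\}$ contains a nonconstant analytic disc centered at $0$. All points of this disc other than $0$ lie in $\Omega_{\mathbf m}$. By the maximum principle, $b^{\mathbf m}=b^*$ on the disc.

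Thus $|b^{\mathbf m}|$ attains the value $|b^*|$ at a point of $\Omega_{\mathbf m}$, which is open in $X_{\mathbf m}$. By the maximum principle again, $b^{\mathbf m}=b^*$ near that point, and so on all of $X_{\mathbf m}$. Hence $\mathbf m\in\cK_k$ if we set $\Pi_k(v):=\Pi_{k-1}(v)+\sum b_\alpha^*v^\alpha$. This completes the induction.

Choose $\mathbf m\in\bigcap_k\cK_k$. In the coordinates above, the Taylor series of $\widehat g$ involves only $\widehat F$. So $\widehat g$ depends on $\widehat F$ near $0$, and on $\BB$ by the identity theorem.
\end{proof}

\section{Corona data concentrated on branching curves}

We now construct a map $F$ for each sequence of sufficiently large numbers $L_1,L_2,\ldots$. The scales are $r_0:=1$ and $r_j:=r_{j-1}/L_j$.

The building block is the polynomial map
$$
\Psi(\omega):=\big(\omega_2+a\omega_3(\omega_2-a),\ 1+a\omega_3\big),\qquad a:=1+\omega_1,\quad\omega\in\CC^3 .
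$$
It has no zeros: if the second component vanishes, the first equals $a\ne0$. Put
$$
p:=\Psi(0)=(0,1),\qquad \cR:=\{\Psi(\omega):|\omega|\le90\},\qquad \delta_0:=\dist(0,\cR)>0 .
$$
We have
\begin{equation}\label{Psi}
\Psi(\omega)-p=\big((1+a\omega_3)\omega_2-a^2\omega_3,\ a\omega_3\big).
\end{equation}
Hence, on $|\omega|\le1/10$, the map $\Psi$ is a submersion and $|\Psi(\omega)-p|\asymp|(\omega_2,\omega_3)|$. The maps
\begin{equation}\label{sections}
\omega^1(v):=\Big(v_1-1,\ v_1,\ \frac{v_2-1}{v_1}\Big),\qquad
\omega^2(v):=\Big(0,\ \frac{v_1+v_2-1}{v_2},\ v_2-1\Big)
\end{equation}
satisfy $\Psi(\omega^l(v))=v$ and $|\omega^l(v)|<11$ on $W_l$. They agree at $v=(1,1)$.

Fix a smooth function $\widehat\beta$ with compact support in $(1/2,3/2)$ and $\widehat\beta(1)=1$. Let $\beta(w):=\frac1{2\pi}\int\widehat\beta(u)e^{iuw}\,du$. On $\{\im w\ge-3/2\}$, both $\beta$ and $\beta'$ are $O((1+|w|)^{-N})$ for every $N$. Fourier inversion gives
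\begin{equation}\label{beta}
\int_\RR\beta(w-u)e^{iu}\,du=e^{iw}.
\end{equation}

We define entire maps $V_j=(F_j-p,Q_j)$, with $F_j$ taking values in $\CC^2$, and curves $\gamma_j$. To begin, let
$$
F_0(x):=\Psi(x_2,x_3,x_4),\qquad Q_0(x):=x_2,\qquad \gamma_0:=\{(e^{i\tau},0,0,0):\tau\in\RR\}.
$$
This pair is $K$-regular at scale $1$ if $K$ is large.

Suppose that $(V_{j-1},\gamma_{j-1})$ is $K$-regular at scale $r_{j-1}$, with associated matrix function $G$. On a component of $\gamma_{j-1}$ of length $\ell_0$, define the phase
$$\theta(\tau):=\frac{2\pi\tau}{\ell_0}\Big\lceil \frac{\ell_0}{2\pi r_j^2}\Big\rceil .$$
Then $e^{i\theta}$ is well defined on $\gamma_{j-1}$. Since $\ell_0\ge cr_{j-1}^2$, we have $r_j^2\theta'=1+O(L_j^{-2})$. Put
\begin{align*}
E_j(x)&:=r_j^{-2}\int_{\gamma_{j-1}}\beta\big(ir_j^{-2}(1-\ip{x,\eta})\big)e^{i\theta(\eta)}\,d\ell(\eta),\\
\Gamma_j(x)&:=r_j^{-2}\int_{\gamma_{j-1}}\beta\big(ir_j^{-2}(1-\ip{x,\eta})\big)e^{i\theta(\eta)}G(\eta)\,d\ell(\eta),
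\end{align*}
and
\begin{equation}\label{rec}
\begin{aligned}
Y_j&:=30L_j\Gamma_jV_{j-1},& P_j&:=\Psi(Y_j)-p,\\
F_j&:=F_{j-1}+P_j,& Q_j&:=Y_{j,1}^2-10^{-4}E_j^{240}.
\end{aligned}
\end{equation}
Here $Y_{j,1}$ is the first component of $Y_j$. To locate points we use
$$
D_j:=d(\cdot,\gamma_{j-1})/r_j,\qquad H_j:=h/r_j^2,\qquad \nu_j:=2D_j^2-H_j .
$$
The quantity $\nu_j$ measures the squared distance from the complex curve bounded by $\gamma_{j-1}$. With $\ep:=1/500$, the new curve is
$$
\gamma_j:=\{\eta\in\Sp:\ V_j(\eta)=0,\ \nu_j(\eta)\le\ep^2\}.
$$
In particular, every point of $\gamma_j$ is within distance $r_j$ of $\gamma_{j-1}$.

From now on, implied constants depend only on $K$ and on an arbitrary exponent $N$. The symbol $o(1)$ denotes a quantity that tends to $0$, uniformly, as $L_j\to\infty$. We assume $L_j\ge L_0$ for all $j$, and we enlarge $L_0$ finitely many times.

\begin{lemma}\label{osc}
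Write $L=L_j$ and $r=r_j$. Let $\Phi$ be the adapted chart of scale $r$ at $\xi\in\gamma_{j-1}$, and put $t:=e^{i(\theta(\xi)+w)}$.
\begin{enumerate}
\item[(i)] At points $\Phi(z,w)\in\BB^r$ with $|w|\le L^{1/10}$,
$$
\begin{aligned}
E_j&=t+O(L^{-2/3}),&\Gamma_j&=tG(\xi)+O(L^{-2/3}),\\
V_{j-1}&=O\big((1+|z|)/L\big),& Y_j&=30tz+O\big((1+|z|)L^{-2/3}\big).
\end{aligned}
$$
\item[(ii)] On $\BB^r$ we have $|E_j|\le5$, $|Y_j|\le90$, and
$$|E_j|+\|\Gamma_j\|+|Y_j|+|P_j|=O\big((1+D_j)^{-N}\big).$$
\item[(iii)] Let $x=\Phi(z,w)\in\overline\BB$. If $\xi$ is a point of $\gamma_{j-1}$ nearest to $x$, then $|z|^2\le\nu_j(x)$ and $2|w|=\nu_j(x)+H_j(x)$. For any $\xi$, if $|z|\le1$ and $|w|\le L^{1/10}$, then $\nu_j(x)\le|z|^2+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{curve} and a covering argument, $\ell(\gamma_{j-1}\cap B(\eta,R))=O(r^2(R/r)^8)$ for $\eta\in\Sp$ and $R\ge r$. For $x\in\BB^r$, the argument of $\beta$ has imaginary part at least $-1$ and modulus $d(x,\eta)^2/r^2$. Summing over dyadic annuli, we see that the part of $\gamma_{j-1}$ where $d(x,\eta)\ge Dr$ contributes $O((1+D)^{-N})$ to $E_j$ and $\Gamma_j$. This proves the decay of $E_j$ and $\Gamma_j$ in (ii).

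Now let $|w|\le L^{1/10}$, so that $|z|=O(L^{1/20})$. Write $\xi=\gamma_{j-1}(\tau_0)$. By Lemma \ref{curve}(ii), for $|u|\le L^{1/8}$ the point $\eta=\gamma_{j-1}(\tau_0+r^2u)$ has coordinates $z'=O(|u|/L)$ and $w'=u+O(u^2/L^2)$. So \eqref{kernel} gives
\begin{equation}\label{arg}
ir^{-2}\big(1-\ip{\Phi(z,w),\eta}\big)=w-u+O(L^{-4/5}).
\end{equation}
Moreover, $e^{i\theta(\eta)}=e^{i(\theta(\xi)+u)}+O(|u|/L^2)$ and $G(\eta)=G(\xi)+O(|u|/L^2)$. The rest of $\gamma_{j-1}$ is at distance at least $crL^{1/16}$ from $\Phi(z,w)$ and contributes $O(L^{-N})$. Integrating over $|u|\le L^{1/8}$ and using \eqref{beta}, we obtain the formulas for $E_j$ and $\Gamma_j$. Lemma \ref{curve}(i) gives
$$LG(\xi)V_{j-1}=z+O\big((|z|^2+|w|)/L\big)=z+O(L^{-9/10}),$$
and the rest of (i) follows.

For (ii), take $\xi$ nearest to the given point, so that $|w|=D_j^2$. Suppose $D_j^2\le L^{1/10}$. Since $|t|\le e^{(3-|z|^2)/2}$, we have $|t|\le e^{3/2}$ and $|tz|\le e$. This gives the bounds $5$ and $90$, and also $L|V_{j-1}|=O(1+D_j)$. If instead $D_j^2>L^{1/10}$, then $L|V_{j-1}|\le KD_j^{20}$. In both cases $Y_j$ inherits the decay of $\Gamma_j$, and $P_j=O(|Y_j|)$. In the second case $E_j$ and $Y_j$ are $o(1)$.

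The first part of (iii) follows from \eqref{height} and $|w|=D_j^2$. For the second part, take $u=\re w$ in \eqref{arg} to get $D_j^2\le\im w+o(1)$, and use \eqref{height} again.
\end{proof}

\begin{theorem}\label{constr}
There are absolute constants $K$ and $L_0$ such that, if all $L_j\ge L_0$, the construction can be continued indefinitely and the following hold for $j\ge1$.
\begin{enumerate}
\item[(i)] $\dist(F_j(x),\cR)\le\delta_0/2$ for $x\in\BB^{r_j}$.
\item[(ii)] $(V_j,\gamma_j)$ is $K$-regular at scale $r_j$, and $\nu_j\le\ep^2/4$ on $\gamma_j$.
\item[(iii)] Let $x\in\overline\BB$ satisfy $\nu_j(x)\le\ep^2$ and $e(x):=|V_j(x)|+H_j(x)\le L_j^{-1/2}$. Then $x=\Phi_{\eta,r_j}(z,w)$ for some $\eta\in\gamma_j$, with $|z|+|w|=O(e(x))$.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume that the earlier stages have been carried out.

Let $x\in\BB^{r_j}$. Let $i\le j$ be the last index with $D_i(x)^2\le L_i^{1/10}$, and put $i=0$ if there is none. If $i\geq1$, then $F_{i-1}(x)-p=O(L_0^{-1/2})$ by Lemma \ref{osc}(i). So $F_i(x)$ is within $O(L_0^{-1/2})$ of $\Psi(Y_i(x))\in\cR$. If $i=0$, then $F_0(x)\in\cR$.

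For $i<l\le j$ we have $D_l(x)>L_0^{1/20}$. For $i<l<j$, the curve $\gamma_l$ lies within $r_l$ of $\gamma_{l-1}$, so
$$D_{l+1}(x)\ge L_{l+1}(D_l(x)-3)\ge2D_l(x).$$
Hence $\sum_{i<l\le j}|P_l(x)|=O(L_0^{-1/20})$, which proves (i). Together with Lemma \ref{osc}(ii), this bounds $|V_j|$ on $\BB^{r_j}$ by an absolute constant that does not involve $K$.

Next, work in the adapted chart of scale $r_j$ at a point of $\gamma_{j-1}$. By Lemma \ref{osc}(i) and the Cauchy estimates, the maps $V_j$ and $H_j$ differ by $O(L_j^{-1/2})$, in the $C^2$ norm on $\{|z|,|w|\le1/4\}$, from
$$
V^*:=\big(\Psi(30tz)-p,\ 900t^2z_1^2-10^{-4}t^{240}\big),\qquad H^*:=2\im w-|z|^2 .
$$
Let $Z^*$ be the compact set where $V^*=0$, $H^*=0$, $|z|\le\ep$ and $|w|\le1/8$. On $Z^*$ we have $|t|\le1$ and $|30tz|\le1/10$. So \eqref{Psi} shows that $Z^*$ consists of the two arcs
$$
z_2=z_3=0,\qquad z_1=\pm t^{119}/3000,\qquad 2\im w=|z_1|^2 .
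$$
In particular, $0<|z|\le\ep/6$ on $Z^*$.

At a point of $Z^*$, the kernel of $dV^*$ is given by $\dot z_2=\dot z_3=0$ and $\dot z_1=119iz_1\dot w$. We record two consequences.
\begin{itemize}
\item If a kernel vector satisfies $\dot w=i\ip{\dot z,z}$, then $\dot z_1(1+119|z_1|^2)=0$. So $dV^*$ is invertible on the space $\{\dot w=i\ip{\dot z,z}\}$.
\item If a kernel vector has $\re\dot w=0$, then $dH^*=2(1+119|z_1|^2)\im\dot w$. So the real map $(V^*,H^*,\re w)$ has invertible derivative.
\end{itemize}
The model depends only on the number $e^{i\theta(\xi)}$. Hence both inverses are bounded by absolute constants.

Let $x$ be as in (iii), and use the chart at a nearest point of $\gamma_{j-1}$. By Lemma \ref{osc}(iii), $|z|\le\ep$ and $|w|\le\ep^2$. By compactness, $(z,w)$ is within $o(1)$ of $Z^*$.

Apply this first to $x\in\gamma_j$. Lemma \ref{osc}(iii) gives $\nu_j(x)\le\ep^2/4$, so $\gamma_j$ is open and closed in $\Sp\cap V_j^{-1}(0)$. The first consequence above and \eqref{horiz} give (R3), with an absolute bound that does not involve $K$. We can therefore fix $K$ larger than these absolute bounds, and choose $L_0$ afterwards.

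For general $x$, apply the inverse function theorem to $(V_j,H_j,\re w)$. It gives a point $\eta$ with $V_j(\eta)=0$ and $H_j(\eta)=0$, whose coordinates are within $O(e(x))$ of those of $x$. This point is within $o(1)$ of $Z^*$, so $\eta\in\gamma_j$ by Lemma \ref{osc}(iii). By \eqref{kernel}, the passage to the chart at $\eta$ is affine with bounded linear part. This proves (iii). The same argument, applied at a point of $Z^*$ with $\re w=0$, shows that $\gamma_j\neq\emptyset$.
\end{proof}

Since $2D_l^2\ge H_l$ on $\BB$, Lemma \ref{osc}(ii) shows that $F:=\lim F_j$ exists locally uniformly in $\BB$, and that
\begin{equation}\label{tail}
|F-F_j|=O(H_{j+1}^{-N}).
\end{equation}
By Theorem \ref{constr}(i), $F$ is bounded and $|F|\ge\delta_0/2$.

We will also need an exact identity. The matrix $\Gamma_j$ is upper triangular, so \eqref{Psi} and \eqref{rec} give
\begin{equation}\label{unip}
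F_j-p=M_jV_{j-1},\qquad M_j=\begin{bmatrix}1&*&*\\0&1&*\end{bmatrix},
\end{equation}
where the starred entries are entire and $O(L_j)$ on $\BB^{r_j}$.

\section{Tubes in a fiber and the B\'ezout equation}

Throughout this section we assume that $L_j=L$ for all $j\ge J$, where $J\geq1$, and we put $\lambda:=\log L$. We show that $F\cdot g=1$ then has no bounded solution. For $j\ge J$, let
$$
\psi_j:=-18\lambda-30H_j-\sqrt{H_j},
$$
and define the {\it tube}
$$
T_j:=\Big\{x\in\BB:\ F(x)=p,\quad \nu_j(x)\le\ep^2,\quad \frac{\lambda}{4L^2}\le H_j(x)\le\lambda,\quad |Q_j(x)|\le e^{\psi_j(x)}\Big\}.
$$
The set to which we apply Theorem \ref{rigid} is $S:=\bigcup_{j\ge J}T_j$. Note that $H_{j+1}=L^2H_j$, so the height ranges of $T_j$ and $T_{j+1}$ overlap where $\lambda/4\le H_{j+1}\le\lambda$.

Suppose that $x\in\BB$, $\nu_j(x)\le\ep^2$ and $H_j(x)\le\lambda$. In the adapted chart of scale $r_j$ at a nearest point of $\gamma_{j-1}$, Lemma \ref{osc} and \eqref{height} give
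\begin{equation}\label{zone}
\begin{gathered}
|z|\le\ep,\qquad |w|\le\lambda,\qquad \tfrac12L^{-1/2}\le|t|\le e^{-H_j/2},\qquad |Y_j|\le\tfrac1{10},\\
E_j=t(1+o(1)),\qquad \|\Gamma_j^{-1}\|=O(L^{1/2}),\qquad V_{j-1}=O(1/L).
\end{gathered}
\end{equation}

\begin{lemma}\label{tube}
Each $T_j$ is nonempty. For $x\in T_j$ the following hold.
\begin{enumerate}
\item[(i)] $V_j(x)=O(L^{-16})$ and $\nu_j(x)\le\ep^2/4$.
\item[(ii)] If $\varphi$ is an automorphism with $\varphi(0)=x$, both singular values of $d(F\circ\varphi)(0)$ are at least a constant $c(L)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\eta\in\gamma_j$ and a small absolute constant $c>0$. In the chart $\Phi_{\eta,r_j}$, Lemma \ref{curve}(i) provides the zero $(\zeta(ic),ic)$ of $V_j$. There $H_j=2c+O(c^2)$ and $D_j\le\sqrt c+\ep/\sqrt8$, so $\nu_j\le3\ep^2/4$. Near this point $(F-p,Q_j)=V_j+O(L^{-N})$ by \eqref{tail}, and $\partial_zV_j$ has a bounded inverse. So $(F-p,Q_j)$ has a zero nearby, and this zero lies in $T_j$.

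(i) Since $H_{j+1}(x)\ge1$, we have $F_{j+1}(x)-p=O(L^{-N})$ by \eqref{tail}. Solving the triangular system \eqref{unip}, with $j+1$ in place of $j$, we get
$$|V_j(x)|\le CL^2(|Q_j(x)|+L^{-N})=O(L^{-16}).$$
Together with \eqref{zone}, this gives $P_j(x)=O(1/L)$, and so $(Y_{j,2},Y_{j,3})=O(1/L)$ at $x$. From $|Q_j(x)|\le L^{-18}$ we get $|Y_{j,1}|\le10^{-2}|t|(1+o(1))+L^{-9}$. Now $Y_j=30tz+O(L^{-2/3})$ and $|t|\ge\frac12L^{-1/2}$. Hence $|z|\le\ep/6+o(1)$, and Lemma \ref{osc}(iii) applies.

(ii) Suppose first that $H_j(x)\ge1/L$, and use the chart of \eqref{zone}. By Lemma \ref{osc}(i) and the Cauchy estimates,
$$
\partial_zF_j=30t\,d\Psi(Y_j)+O(L^{-2/3})\quad\text{at }x .
$$
The singular values of this matrix are at least $cL^{-1/2}$. By \eqref{tail} and the Cauchy estimates on a polydisc of radius $c/L$, the derivative of $F-F_j$ is $O(L^{-N})$.

Suppose next that $H_j(x)<1/L$. By (i) and Theorem \ref{constr}(iii), $x$ has coordinates $O(1/L)$ in a chart $\Phi_{\eta,r_j}$ with $\eta\in\gamma_j$. So $\partial_zV_j$ has a bounded inverse at $x$. In this chart, the derivative of $M_{j+1}$ at $x$ is $O(L^3)$, by the Cauchy estimates on a polydisc of radius $c/L^2$. Therefore \eqref{unip} and (i) give
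$$
\partial_zF_{j+1}=M_{j+1}\,\partial_zV_j+O(L^{-13})\quad\text{at }x .
$$
The singular values of $M_{j+1}$ are at least $c/L$, and the derivative of $F-F_{j+1}$ is $O(L^{-N})$.

In both cases, the derivative of $F$ in the chart has singular values at least $c/L$. Moreover, the chart maps a polydisc of radius $c/L^2$ about the coordinates of $x$ into $\BB$. The Cauchy estimates for $\varphi^{-1}\circ\Phi$ on this polydisc yield (ii).
\end{proof}

The next lemma says that each tube ends well inside its neighbors. This is the purpose of the square in the definition of $Q_j$.

\begin{lemma}\label{relay}
Let $j\ge J$.
\begin{enumerate}
\item[(i)] If $x\in T_j$ and $H_{j+1}(x)\le\lambda/3$, then $x\in T_{j+1}$.
\item[(ii)] If $x\in T_{j+1}$ and $H_{j+1}(x)\ge2\lambda/3$, then $x\in T_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $x$ lies in the required range of heights. All functions below are evaluated at $x$.

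(i) Here $\lambda/4\le H_{j+1}\le\lambda/3$. By Lemma \ref{tube}(i) and Theorem \ref{constr}(iii), $x$ has coordinates $O(\lambda/L^2)$ in a chart of scale $r_j$ at a point of $\gamma_j$. At scale $r_{j+1}$ they become $z=O(\lambda/L)$ and $w=O(\lambda)$. So $\nu_{j+1}=o(1)$ by Lemma \ref{osc}(iii), and \eqref{zone} holds with $j+1$ in place of $j$. It gives $|E_{j+1}|\le2L^{-1/8}$. Also $Y_{j+1}=O(L|V_j|)=O(L^{-15})$. Hence
$$
|Q_{j+1}|=O(L^{-30}),\qquad\text{while}\qquad e^{\psi_{j+1}}\ge L^{-28}e^{-\sqrt\lambda}\ge L^{-29}.
$$

(ii) We have $d(x,\gamma_j)^2\le\lambda r_{j+1}^2$, and $2D_j^2\le\ep^2/4$ on $\gamma_j$. Hence $\nu_j\le\ep^2/4+o(1)$.

By \eqref{zone} for $j+1$, we have $|E_{j+1}|\le2L^{-1/3}$. Also $|Q_{j+1}|\le L^{-38}$. Thus $|Y_{j+1,1}|\le2L^{-19}$. The bound for $\Gamma_{j+1}^{-1}$ gives $|V_j|\le CL^{-1/2}|Y_{j+1}|$. Since $F=p$,
$$
|(Y_{j+1,2},Y_{j+1,3})|\le C|P_{j+1}|\le C(|V_j|+L^{-N})\le CL^{-1/2}|Y_{j+1}|+O(L^{-N}).
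$$
It follows that $Y_{j+1}=O(L^{-19})$, and so $|Q_j|\le|V_j|\le L^{-19}$. On the other hand, $H_j\le\lambda/L^2$ gives $e^{\psi_j}\ge\frac12L^{-18}$.
\end{proof}

\begin{theorem}\label{nosol}
If the sequence $(L_j)$ is eventually constant, then $F\cdot g=1$ has no bounded holomorphic solution.
\end{theorem}

\begin{proof}
We check the hypotheses of Theorem \ref{rigid}. Constants may now depend on $L$. By Lemma \ref{tube}, $S$ has points arbitrarily close to $\Sp$, and (a) holds.

Let $x\in S$ be close to $\Sp$. By Lemma \ref{relay}, we can choose $j$ so that
$$
x\in T_j,\qquad \frac\lambda{3L^2}\le H_j(x)\le\frac{2\lambda}3 .
$$
Let $\varphi(0)=x$ and $y:=\varphi^{-1}(0)$. The standard identities for automorphisms \cite[Theorem 2.2.5]{Ru} give, for small $\zeta$ and all $\eta\in\Sp$,
$$
H_j(\varphi(\zeta))=H_j(x)\frac{1-|\zeta|^2}{|1-\ip{\zeta,y}|^2},\qquad d(\varphi(\zeta),\eta)=(1+O(|\zeta|))\,d(x,\eta).
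$$
Recall that $\nu_j(x)\le\ep^2/4$ and $D_j(x)^2\le\lambda$. So there is $\delta>0$, independent of $x$, such that for $|\zeta|<\delta$ the point $\varphi(\zeta)$ satisfies the conditions on $\nu_j$ and $H_j$ in the definition of $T_j$.

The Levi forms at $0$ of $-H_j\circ\varphi$ and $-\sqrt{H_j\circ\varphi}$ are
$$
H_j(x)\big(|\zeta|^2-|\ip{\zeta,y}|^2\big)\ge0\quad\text{and}\quad
\sqrt{H_j(x)}\big(\tfrac12|\zeta|^2-\tfrac14|\ip{\zeta,y}|^2\big)\ge\tfrac14\sqrt{H_j(x)}\,|\zeta|^2 .
$$
The derivatives of $\psi_j\circ\varphi$ near $0$ are bounded independently of $x$. After decreasing $\delta$, Taylor's formula therefore gives
$$\psi_j(\varphi(\zeta))\ge\re\Lambda(\zeta)+\delta|\zeta|^2,\qquad |\zeta|<\delta,$$
where $\Lambda$ is a holomorphic quadratic polynomial with uniformly bounded coefficients and $\Lambda(0)=\psi_j(x)$. Then $q:=e^{-\Lambda}\,(Q_j\circ\varphi)$ satisfies (b), after one more decrease of $\delta$.

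Suppose now that $g$ is a bounded solution. Theorem \ref{rigid} gives automorphisms $\varphi_k$ and a limit $(\widehat F,\widehat g)$ such that $\widehat F\cdot\widehat g=1$ and $\widehat g$ depends on $\widehat F$.

Fix $k$, let $x=\varphi_k(0)\in T_j$, and let $\Phi$ be the chart of \eqref{zone}. For $|z|<1$, the point $\Phi(z,i)$ has $H_j\ge1/2$ and is within distance $Cr_j$ of $x$. So it lies within a bounded Bergman distance of $x$. By Lemma \ref{osc}(i) and \eqref{tail},
$$
F(\Phi(z,i))=\Psi(30tz)+O(L^{-1/2}),\qquad |z|<1,
$$
with an absolute implied constant. Here $t$ is constant and $|30t|=30/e>11$. With $\omega^l$ as in \eqref{sections}, put
$$
\sigma_{l,k}(v):=\varphi_k^{-1}\Big(\Phi\Big(\frac{\omega^l(v)}{30t},\,i\Big)\Big),\qquad v\in W_l,\quad l=1,2.
$$
These maps take values in a fixed compact subset of $\BB$, and $\sigma_{1,k}(1,1)=\sigma_{2,k}(1,1)$. They satisfy $|F(\varphi_k(\sigma_{l,k}(v)))-v|\le1/100$. Along a subsequence they converge to maps $\sigma_1,\sigma_2$ which satisfy the hypotheses of Lemma \ref{hartogs} for $\widehat F$. This is a contradiction.
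\end{proof}

\section{Multipliers, commutant lifting, and regular domains}

In this section we let $L_j\to\infty$ and show that $F$ becomes a multiplier of every $\cH_s$, $s>1$. The reason is that the length of $\gamma_j$ grows at most exponentially, while $r_j$ decreases faster than any geometric sequence. Constants may now depend on $s$ and on the sequence $(L_j)$.

\begin{lemma}\label{length}
Assume that $L_j\to\infty$, and let $s>1$. Then
$$
\ell(\gamma_{j-1}\cap B(x,R))\le CR^2(R/r_j)^{s-1},\qquad x\in\overline\BB,\quad R\ge r_j,\quad j\ge1 .
$$
\end{lemma}

\begin{proof}
We may assume that $x\in\Sp$ and $R\le1$. Choose a maximal $r_l$-separated set $\{\xi_m\}$ in $\gamma_{l-1}\cap B(x,R+r_l)$. The balls $B(\xi_m,2r_l)$ cover $\gamma_l\cap B(x,R)$, and the balls $B(\xi_m,r_l/3)$ meet $\Sp$ in disjoint sets. By Lemma \ref{curve}(ii),
$$
\ell(\gamma_l\cap B(x,R))\le C_1\,\ell(\gamma_{l-1}\cap B(x,R+2r_l))
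$$
with an absolute constant $C_1$. Choose $i\le j-1$ with $r_{i+1}\le R\le r_i$. Iterating, we get
$$
\ell(\gamma_{j-1}\cap B(x,R))\le C_1^{j-1-i}\,\ell(\gamma_i\cap B(x,5R))\le CC_1^{j-1-i}R^2 .
$$
Finally, $R/r_j\ge L_{i+2}\cdots L_j$, which is a product of $j-1-i$ factors, and $L_l^{s-1}\ge C_1$ for all but finitely many $l$.
\end{proof}

\begin{lemma}\label{mult}
If $L_j\to\infty$, then both components of $F$ belong to $\cM_s$ for every $s>1$.
\end{lemma}

\begin{proof}
We may assume $1<s<2$. As $F_0$ is a polynomial, it suffices to treat $P:=F-F_0=\sum_{j\geq 1}P_j$. By \eqref{norm} with $a=5$ and the Leibniz rule, we must show that
\begin{equation}\label{leib}
\int_\BB|h^l\sR^lP|^2\,|h^a\sR^ag|^2\,h^{s-5}\vol\le C\|g\|_{\cH_s}^2,\qquad l+a=5 .
\end{equation}
Since $P$ is bounded, so is $h^l\sR^lP$. Thus \eqref{leib} follows from \eqref{norm} when $a\ge2$.

Let $a\le1$, so that $l\ge4$. Apply the Cauchy estimates to $u\mapsto P_j(e^ux)$ on $|u|\le r_j^2/2$, and use Lemma \ref{osc}(ii). This gives $|h^l\sR^lP_j|\le CH_j^l(1+D_j)^{-N}$. Since $H_j\le2D_j^2$ and $h^l\sR^lP$ is bounded, it remains to show that $g\mapsto h^a\sR^ag$ is bounded from $\cH_s$ to $L^2(\mu)$, where
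$$
d\mu:=\sum_{j\ge1}H_j^4(1+D_j)^{-20}h^{s-5}\vol .
$$
This operator times its adjoint has kernel
$$h(x)^ah(y)^a\,\sR_x^a\overline{\sR}{}_y^a(1-\ip{x,y})^{-s}=O(d(x,y)^{-2s}).$$
Put $\epsilon:=(s-1)/4$. By Schur's test, it suffices to prove that
\begin{equation}\label{schur}
\int_\BB d(x,y)^{-2s}h(y)^{-\epsilon}\,d\mu(y)\le Ch(x)^{-\epsilon},\qquad x\in\BB .
\end{equation}

By Lemma \ref{curve}(ii),
$$(1+D_j(y))^{-20}\le Cr_j^{-2}\int_{\gamma_{j-1}}(1+d(y,\eta)/r_j)^{-20}\,d\ell(\eta).$$
Fix $\eta\in\Sp$, and write $r=r_j$ and $\varrho:=r+d(x,\eta)$. We claim that
\begin{equation}\label{cell}
\int_\BB\frac{r^{-8}\,h(y)^{s-1-\epsilon}}{(1+d(y,\eta)/r)^{20}\,d(x,y)^{2s}}\vol(y)\le Cr^{2s-2\epsilon}\varrho^{-2s}.
\end{equation}
Where $d(x,y)\ge\varrho/4$, use $h(y)\le2d(y,\eta)^2$ and the volume bound of Section 1. This part is at most $C\varrho^{-2s}r^{-8+2(s-1-\epsilon)+10}$, as required. Where $d(x,y)<\varrho/4$, we have $r+d(y,\eta)\ge3\varrho/4$, and we use $h(y)\le2d(x,y)^2$. This part is at most $C(r/\varrho)^{20}r^{-8}\varrho^{8-2\epsilon}$, which is also bounded by the right side of \eqref{cell}.

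Let $\varrho_j:=r_j+\sqrt{h(x)}$. Since $h(x)\le2d(x,\eta)^2$, Lemma \ref{length} and a dyadic decomposition give
$$
\int_{\gamma_{j-1}}(r_j+d(x,\eta))^{-2s}\,d\ell(\eta)\le C(r_j\varrho_j)^{1-s}.
$$
So the left side of \eqref{schur} is at most $C\sum_jr_j^{-2\epsilon}(r_j/\varrho_j)^{s-1}$. Split this sum at $r_j=\sqrt{h(x)}$. Both parts are dominated by geometric series, and both are $O(h(x)^{-\epsilon})$.
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $n\ge4$. There is a pair $F=(F^{(1)},F^{(2)})$ of functions in $\bigcap_{s>1}\cM_s$, with $\inf_{\BB_n}|F|>0$, such that $F\cdot g=1$ has no bounded holomorphic solution on $\BB_n$. Consequently, $\cM_s$ satisfies the corona theorem if and only if $s\le1$.
\end{theorem}

\begin{proof}
Let $n=4$. We choose the sequence $(L_j)$ in blocks, starting with $J_0:=0$. Suppose that $L_j$ has been chosen for $j\le J_{i-1}$. Continue the sequence with the constant value $L_0+i$, and call the resulting map $F'$. By Theorem \ref{nosol} and Montel's theorem, there are a compact set $X\subset\BB$ and a number $\eta>0$ such that
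$$
\sup_X|F'\cdot g-1|>\eta\qquad\text{for every holomorphic $g$ on $\BB$ with }|g|\le i .
$$
The constant in \eqref{tail} does not depend on the sequence. So we can choose $J_i>J_{i-1}$ such that every continuation of the first $J_i$ stages has a limit within $\eta/i$ of $F'$ on $X$. We keep $L_j=L_0+i$ for $J_{i-1}<j\le J_i$.

For the final map $F$, the B\'ezout equation has no solution with $|g|\le i$, for any $i$. Since $L_j\to\infty$, Lemma \ref{mult} applies, and $|F|\ge\delta_0/2$.

For $n>4$, regard $F$ as a function of the first four variables. It is still a multiplier, and a bounded solution would restrict to one on $\BB_4$. The last assertion follows from Theorem \ref{csw} and the inclusion $\cM_s\subseteq H^\infty(\BB_n)$.
\end{proof}

The first application shows how badly intertwining lifting fails beyond $s=1$. There need not be any bounded lifting, even for an isomorphism whose domain is $\cH_s$ itself.

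\begin{theorem}\label{lift}
Let $n\ge4$ and $s>1$.
\begin{enumerate}
\item[(i)] There is a surjective row multiplier $M_F:\cH_s\otimes\CC^2\to\cH_s$ with no multiplier right inverse. Thus the Toeplitz corona theorem fails on $\cH_s$ with every constant.
\item[(ii)] There are a co-invariant subspace $\cN\subset\cH_s\otimes\CC^2$ and an invertible operator $X:\cH_s\to\cN$ with
$$XM_{x_i}=P_\cN(M_{x_i}\otimes I)X,\qquad i=1,\ldots,n,$$
such that $X$ is not of the form $P_\cN M_g$ for any multiplier $g$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $F$ from Theorem \ref{main}. Part (i) follows from Theorem \ref{csw}. For (ii), let $\cN:=(\ker M_F)^\perp$ and $X:=(M_F|_\cN)^{-1}$. The intertwining relations hold because $M_F=M_FP_\cN$. If $X=P_\cN M_g$, then $M_FM_g=I$, which is impossible.
\end{proof}

Finally, we return to the regular domains of \cite{Po1}, \cite{Po2}.

\begin{theorem}\label{regular}
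Let $f$ be a positive regular polynomial in $n\ge4$ indeterminates. There is a triple of functions on $\cD_f^\circ$, each a multiplier for the kernel $\kappa_f^s$ for every $s>1$, which is bounded below and has no bounded B\'ezout solution. In particular, the corona theorem fails for the multiplier algebra of $\kappa_f^s$ for every $s>1$.
\end{theorem}

\begin{proof}
The map $\mathbf b(x):=(\sqrt{a_\alpha}\,x_\alpha)_\alpha$ embeds $\CC^n$ as a submanifold $Z$ of some $\CC^m$. We have $\cD_f^\circ=\mathbf b^{-1}(\BB_m)$ and $\kappa_f=(1-\ip{\mathbf b,\mathbf b})^{-1}$. So composition with $\mathbf b$ takes $\cM_s(\BB_m)$ into the multipliers of $\kappa_f^s$. It suffices to find a triple in $\bigcap_{s>1}\cM_s(\BB_m)$ that is bounded below and has no bounded solution on $Z\cap\BB_m$.

The manifold $Z$ is transversal to the sphere, because $\ip{d\mathbf b(x)x,\mathbf b(x)}>0$ for $x\neq0$. After a unitary change of variables, we may assume that $e_1\in Z$ and that $e_2,e_3,e_4$ are tangent to $Z$ at $e_1$. Near $e_1$, the manifold $Z$ then contains a holomorphic graph $(X',\Xi(X'))$ over the first four coordinates, with
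$$
\Xi(X')=O\big(|X_1-1|+|X_2|^2+|X_3|^2+|X_4|^2\big).
$$
For $0<\tau<1$, consider the automorphism
$$
\varphi_\tau(X):=\frac{\big(X_1-\tau,\ \sqrt{1-\tau^2}\,X_2,\ \ldots,\ \sqrt{1-\tau^2}\,X_m\big)}{1-\tau X_1}.
$$
The same formula defines an automorphism of $\BB_4$. For $y\in\BB_4$, let $\iota_\tau(y)$ be the point of the graph above $\varphi_\tau^{-1}(y)$. On each compact subset of $\BB_4$ it is defined for $\tau$ near $1$, and
$$\varphi_\tau(\iota_\tau(y))=\big(y,O(\sqrt{1-\tau})\big).$$
Hence $\iota_\tau(y)\in Z\cap\BB_m$ for $\tau$ near $1$.

Let $F$ be the pair of Theorem \ref{main} on $\BB_4$, regarded as a function on $\BB_m$. Take numbers $t_k\in(0,1)$ decreasing to $0$, and put $\tau_k:=(1-t_k)/(1+t_k)$. With $w:=(1-X_1)/(1+X_1)$, which lies in the right half-plane, define
$$
\chi_k:=\frac{w}{w+t_k/k}\cdot\frac{kt_k}{w+kt_k},\qquad
\widetilde F:=\sum_k\chi_k\,(F\circ\varphi_{\tau_k}),\qquad \Theta:=1-\sum_k\chi_k .
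$$
We have $|\chi_k|\le\min\{1,\,k|w|/t_k,\,kt_k/|w|\}$. At the point $\iota_{\tau_k}(y)$ we have $w=t_k(1-y_1)/(1+y_1)$. Fix a small $\eta\in(0,1/4)$. If $t_k$ decreases fast enough, the following two properties hold.
\begin{itemize}
\item At each point, the sum of $|\chi_l|$ over all indices $l$ but one is at most $\eta$.
\item $\chi_k\circ\iota_{\tau_k}\to1$ and $\sum_{l\ne k}|\chi_l\circ\iota_{\tau_k}|\to0$, locally uniformly in $\BB_4$.
\end{itemize}

By the first property, $(\sqrt{\chi_k})_k$ is a bounded $\ell^2$-valued function of $X_1$. So it is both a row and a column multiplier of $\cH_s(\DD)$, and hence of $\cH_s(\BB_m)$, for every $s\geq1$. The functions $F\circ\varphi_{\tau_k}$ all have the same multiplier norm. It follows that $\Theta$ and the components of $\widetilde F$ lie in $\cM_s(\BB_m)$ for every $s>1$.

Where $|\Theta|\le1/4$, some $\chi_k$ has modulus at least $1/2$, and so $|\widetilde F|\ge\frac12\inf|F|-\eta\sup|F|$. Thus $(\widetilde F,\Theta)$ is bounded below if $\eta$ is small.

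By the second property, $(\widetilde F,\Theta)\circ\iota_{\tau_k}\to(F,0)$ locally uniformly in $\BB_4$. If $g$ were a bounded solution on $Z\cap\BB_m$, a limit of the maps $g\circ\iota_{\tau_k}$ would yield a bounded solution for $F$ on $\BB_4$. This contradicts Theorem \ref{main}.
\end{proof}

We end with a remark on the dimension. Two variables are spent on the target of $F$, so that Hartogs' theorem applies. The other two make the fiber a surface, and a thin tube in a surface can contain analytic discs and still have interior. The argument does not determine for which $s>1$ the corona theorem holds for $\cM_s$ when $n=2$ or $n=3$.

\end{document}
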